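\documentclass{amsart}
\usepackage{amssymb, amsmath}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}

\def\e{\varepsilon}
\def\D{\Delta}
\def\s{\sigma}
\def\R{\mathbb R}
\def\M{\widetilde{M}}
\def\MM{\widehat{M}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title{Entropy and scalar curvature for aspherical three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the universal cover of a closed aspherical three-manifold with scalar curvature at least $-6$, the Brownian motion has entropy $h\le 4$ and linear drift $\ell\le 2$. Only hyperbolic metrics attain either bound. This is the Brownian form of an entropy conjecture of Agol, Storm and Thurston, which is false for the volume entropy. In dimension at least four there is no such bound.
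\end{abstract}
\maketitle

Let $(M,g)$ be a closed connected Riemannian manifold, with universal cover $\M$ and fundamental group $G$. Write $R$ for the scalar curvature and $R_-=\max(-R,0)$. Fix $o\in\M$. Let $p_t(x,y)$ be the kernel of $e^{t\D}$ on $\M$, and $X_t$ the diffusion with generator $\D$ started at $o$. Four numbers measure the size of $\M$ at infinity:
\begin{itemize}
\item the bottom $\lambda$ of the $L^2$ spectrum of $-\D$,
\item the linear drift $\ell=\lim_{t\to\infty}\frac1t d(o,X_t)$,
\item the Kaimanovich entropy $h=\lim_{t\to\infty}-\frac1t\ln p_t(o,X_t)$,
\item the volume entropy $v=\lim_{r\to\infty}\frac1r\ln\vol B(o,r)$.
\end{itemize}
The limits defining $\ell$ and $h$ hold almost surely (\cite{Gu}, \cite{K}). By \cite{L1}, \cite{L2} and \cite{Gu},
\begin{equation}\label{chain}
\max(4\lambda,\ell^2)\;\le\;h\;\le\;\ell v\;\le\;v^2 .
\end{equation}
For hyperbolic three-space, $4\lambda=\ell^2=h=v^2=4$ and $R=-6$. Recall that $M$ is {\it aspherical} if $\M$ is contractible. Our main result is

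\medskip

{\bf Theorem A.} {\it Let $(M,g)$ be a closed aspherical Riemannian three-manifold. Then
\begin{equation}\label{main}
h\;\le\;\frac23\left(\frac1{\vol M}\int_M R_-^{3/2}\right)^{2/3},
\end{equation}
with equality if and only if $g$ has constant sectional curvature.}

\medskip

Together with (\ref{chain}), this gives:

\begin{cor}\label{cor}
If moreover $R\ge-6$, then $h\le4$, $\ell\le2$ and $\lambda\le1$. Equality in any one of these holds if and only if $g$ has constant curvature $-1$.
\end{cor}

Under the hypothesis $\Ric\ge-(n-1)$ in dimension $n$, all the terms of (\ref{chain}) are at most $(n-1)^2$, and equality characterizes hyperbolic metrics (\cite{W}, \cite{LW}). The problem is to decide which of these bounds follow from the scalar curvature alone. Agol, Storm and Thurston \cite{AST} conjectured that a metric with $R\ge-6$ on a closed hyperbolic three-manifold has $v\le2$. Kazaras, Song and Xu \cite{KSX} found counterexamples on every such manifold; see \cite{WZ2} for the problem near the hyperbolic metric. At the other end of (\ref{chain}), the bound on $\lambda$ is known to be true. It was obtained with spinors by Davaux \cite{D} and by J. Wang and Zhu \cite{WZ1}, in all dimensions under topological hypotheses, and with the Green function by Munteanu and Wang \cite{MW} in dimension three. Recent work on its equality case is described in \cite{JZ}.

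The two Brownian invariants lie between these results. As far as we know, no sharp bound for them in terms of scalar curvature was available, and we have not seen this form of the conjecture stated in print. Corollary \ref{cor} settles it in dimension three, and Theorem C below settles it, negatively, in all higher dimensions.

\medskip

One reason for the conjecture of \cite{AST} is that, with the work of Besson, Courtois and Gallot \cite{BCG}, it would imply that the hyperbolic metric has least volume among the metrics with $R\ge-6$. The estimate behind Theorem A is strong enough for this. Set
$$E(g)\;=\;\inf_\Phi\int_M|d\Phi|^3,$$
where $\Phi$ runs over the smooth $G$-equivariant maps from $\M$ to the unit sphere of $\ell^2(G)$ and $|d\Phi|$ is the Hilbert--Schmidt norm. In dimension three, $E(g)$ depends only on the conformal class of $g$.

\medskip

{\bf Theorem B.} {\it Let $(M,g)$ be a closed aspherical Riemannian three-manifold with $G$ nonamenable. Then $E(g)\le\int_M(R_-/6)^{3/2}$.}

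\medskip

Suppose that $M$ is oriented and carries a metric $g_0$ of curvature $-1$. By \cite{BCG} (see also \cite{So}), the volume $\int_M\operatorname{Jac}\Phi$ of any map $\Phi$ as above is at least $3^{-3/2}\vol(M,g_0)$. Since $\operatorname{Jac}\Phi\le3^{-3/2}|d\Phi|^3$, we obtain:

\begin{cor}
In this situation, every metric $g$ on $M$ satisfies
$$\vol(M,g_0)\;\le\;E(g)\;\le\;\int_M(R_-/6)^{3/2}.$$
\end{cor}

The inequality between the two outer terms is a known consequence of Perelman's work (see \cite{AST}, \cite{KL}). The proof given here does not use the Ricci flow.

\medskip

Some topological hypothesis is needed in Theorem A. The connected sum of two copies of $S^1\times S^2$ has a metric with $R>0$. Its fundamental group is nonamenable, so $h>0$, and rescaling makes $h$ as large as we wish. In higher dimensions asphericity does not help:

\medskip

{\bf Theorem C.} {\it Let $M$ be a closed oriented manifold of dimension $n\ge4$ with $G$ nonamenable, for instance a hyperbolic manifold. Then $M$ carries metrics with $R\ge-1$ for which $h$ and $\ell$ are arbitrarily large.}

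\medskip

The method comes from Ledrappier's proof of $\ell^2\le h$ in \cite{L2}. He compactifies $\M$ by normalized distance functions and suspends the compactification over $M$. By averaging along an interior leaf, he obtains a harmonic measure which turns the asymptotic invariant into an integral. We do the same with normalized Green functions. We average between two level surfaces of the Green function instead of averaging in time, so that the Gauss--Bonnet formula applies before the limit is taken. The computation on level surfaces is Stern's form \cite{St} of the Schoen--Yau rearrangement, and its application to the Green function is due to Munteanu and Wang \cite{MW}. What we add is that the limit measure bounds the entropy and is uniformly distributed over $M$.

Section 1 describes the construction and reduces Theorem A to three propositions, which are proved in Sections 2, 3 and 4. Theorems B and C are proved in Sections 5 and 6.

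\section{The Martin lamination}

In Sections 1 to 5, $M$ is a closed aspherical three-manifold.

We first dispose of the case where $G$ is amenable. By geometrization, $M$ is then modelled on $\R^3$, Nil or Sol, and $G$ has a polycyclic subgroup of finite index (see \cite{AFW}). A polycyclic cover of a closed manifold has $h=0$ (\cite{K}), so (\ref{main}) holds. Equality means that $R\ge0$, and a closed aspherical three-manifold with $R\ge0$ is flat (\cite{GL2}). This is the only place where geometrization is used.

From now on $G$ is nonamenable. Then $\lambda>0$ (\cite{Br}), and $h>0$ by (\ref{chain}). The letter $C$ denotes positive constants which do not depend on the parameter $r$ introduced below.

By the Cauchy--Schwarz inequality, the compactness of $M$ and the Gaussian upper bound for bounded times (\cite{CLY}),
\begin{equation}\label{heat}
p_t(x,y)\le Ce^{-\lambda t}\qquad\text{if }t\ge1\text{ or }d(x,y)\ge1 .
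\end{equation}
Hence the Green function $\mathcal G(x,y)=\int_0^\infty p_t(x,y)\,dt$ is finite off the diagonal. Set
$$u=\mathcal G(o,\cdot),\qquad w=\ln u .$$
Then $\D u=-\delta_o$, and $u$ tends to $0$ at infinity by (\ref{heat}) and dominated convergence.

For $y\in\M$, let $k_y=\mathcal G(y,\cdot)$, considered up to a positive constant factor. The {\it Martin compactification} $\MM=\M\cup\partial\M$ is obtained by adding the limits of these functions, normalized at $o$, as $y\to\infty$. It is a compact metrizable space in which $\M$ is open, and the action of $G$ extends to it. For $\xi\in\partial\M$, the function $k_\xi$ is positive and harmonic on $\M$. By the Harnack inequality and elliptic estimates, the convergence to $k_\xi$ is smooth on compact sets.

As in \cite{L2}, we form the compact space
$$Y=G\backslash(\M\times\MM).$$
It fibers over $M$, and it is laminated by the images of the sets $\M\times\{\xi\}$. Let $Y'\subset Y$ be the compact set of classes $[x,\xi]$ such that $\xi\in\partial\M$ or $d(x,\xi)\ge1$. With derivatives taken in $x$, define
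\begin{equation}\label{defS}
\s=|\nabla\ln k_\xi|,\qquad
S=\nabla^2\ln k_\xi-\tfrac12\,d\ln k_\xi\otimes d\ln k_\xi+\tfrac12\,\s^2g .
\end{equation}
These expressions do not depend on the normalization of $k_\xi$. Therefore $\s$ and $|S|$ are continuous functions on $Y'$, and in particular $\s\le C$ there. In integrals over $\M$, the letters $\s$ and $S$ refer to the leaf $\xi=o$, on which $k_\xi=u$.

Choose $a$ so that $w>a$ on the ball $B(o,2)$. Let $\zeta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For large $r$, put
$$\chi_r(s)=\zeta(s+r)^4\,\zeta(a-s)^4,\qquad F_r=\chi_r(w)\,u,\qquad Z_r=\int_{\M}F_r .$$
The function $F_r$ is smooth and is supported in the compact set $\{-r\le w\le a\}$. Let $m_r$ be the image of $Z_r^{-1}F_r\,dx$ under $x\mapsto[x,o]$. It is a probability measure on $Y'$. We fix a sequence $r\to\infty$ along which $m_r$ converges weakly, and we call the limit $m$.

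A measure on $Y$ is {\it harmonic} if it annihilates the leafwise Laplacian of every function which is continuous together with its first two leafwise derivatives (\cite{Ga}). Theorem A is a consequence of the next three statements.

\begin{prop}\label{measure}
The measure $m$ is harmonic and is carried by $G\backslash(\M\times\partial\M)$. It projects to the normalized volume of $M$, and $\int\s^2\,dm\ge h$.
\end{prop}

\begin{prop}\label{curvature}
There is $c>0$ such that
$$c\int|S|^2\,dm+\frac32\int\s^3\,dm\;\le\;-\int R\,\s\,dm .$$
\end{prop}

\begin{prop}\label{rigid}
Assume that $R\equiv-6$, and that $\s=2$ and $S=0$ $m$-almost everywhere. Then $g$ has constant curvature $-1$.
\end{prop}

\begin{proof}[Proof of Theorem A]
All norms are taken with respect to $m$. By Proposition \ref{measure}, the right-hand side of (\ref{main}) is $\frac23\|R_-\|_{3/2}$, and $\|\s\|_3>0$. By Proposition \ref{curvature} and H\"older's inequality,
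$$c\|S\|_2^2+\tfrac32\|\s\|_3^3\;\le\;\int R_-\,\s\,dm\;\le\;\|R_-\|_{3/2}\,\|\s\|_3 .$$
It follows that
\begin{equation}\label{cubic}
h\;\le\;\|\s\|_2^2\;\le\;\|\s\|_3^2\;\le\;\tfrac23\|R_-\|_{3/2},
\end{equation}
which proves (\ref{main}).

Suppose that equality holds, and rescale $g$ so that $h=4$. Then $\s=2$ and $S=0$ almost everywhere. Equality in H\"older's inequality gives $R_-=6$ almost everywhere, hence $R\equiv-6$ on $M$. Proposition \ref{rigid} applies. Conversely, flat and hyperbolic metrics give equality.
\end{proof}

\section{Proof of Proposition \ref{measure}}

For every regular value $t$ of $u$, the set $\{u\ge t\}$ is a compact neighborhood of $o$, so $\int_{\{u=t\}}|\nabla u|=1$. By Sard's theorem and the coarea formula, for every bounded Borel function $\varphi$ with compact support,
\begin{equation}\label{flux}
\int_{\M}\varphi(w)\,\s^2u\;=\;\int_0^\infty\varphi(\ln t)\,\frac{dt}t\;=\;\int_\R\varphi(s)\,ds .
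\end{equation}
Taking $\varphi=\chi_r$ and using $\s\le C$, we find
\begin{equation}\label{Z}
Z_r\int\s^2\,dm_r=r+O(1),\qquad Z_r\ge r/C .
\end{equation}

Since $\D w=-\s^2$ away from $o$, we have $\D F_r=(\chi_r''+\chi_r')(w)\,\s^2u$. The derivatives of $\chi_r$ are uniformly bounded and are supported in two intervals of length one. Thus $\int|\D F_r|\le C$ by (\ref{flux}). For a test function $f$ on $Y$, integration by parts on the leaf $\xi=o$ gives
$$\Big|\int\D f\,dm_r\Big|\;\le\;CZ_r^{-1}\sup|f|\;\longrightarrow\;0 .$$
So $m$ is harmonic. Its projection to $M$ annihilates $\D f$ for every $f\in C^\infty(M)$, and is therefore the normalized volume. For each $D$, the open set $\{[x,\xi]:\xi\in\M,\ d(x,\xi)<D\}$ has $m_r$-measure at most $Z_r^{-1}\int_{B(o,D)}u$. This tends to $0$, so $m$ is carried by the boundary leaves.

It remains to compare $Z_r$ with the entropy. The principle that the Green function decays at the rate $h$ along trajectories is known for random walks (\cite{BHM}); we prove what we need. We have $Z_r\le\tau(r)$, where
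$$\tau(r)\;=\;\int_{\{w\ge-r\}}u\;=\;\int_0^\infty\mathbb P\big(u(X_t)\ge e^{-r}\big)\,dt .$$
For $t\ge1$, Markov's inequality and (\ref{heat}) give
\begin{equation}\label{tail}
\mathbb P\big(u(X_t)\ge e^{-r}\big)\;\le\;e^r\,\mathbb E\,u(X_t)\;=\;e^r\int_t^\infty p_s(o,o)\,ds\;\le\;Ce^{r-\lambda t}.
\end{equation}
In particular, for $r\ge1$,
\begin{equation}\label{tau}
\tau(r)\le Cr,\qquad \vol\{w\ge-r\}\le e^r\tau(r)\le Cre^r .
\end{equation}
Fix $s>1/h$, and choose $h'<h$ with $h's>1$. For $t=rs$,
$$\mathbb P\big(u(X_t)\ge e^{-r}\big)\;\le\;\mathbb P\big(p_t(o,X_t)>e^{-h't}\big)+e^{-h't}\vol\{w\ge-r\}.$$
As $r\to\infty$, the first term tends to $0$ by the definition of $h$, and the second by (\ref{tau}). Now
$$\frac{\tau(r)}r=\int_0^\infty\mathbb P\big(u(X_{rs})\ge e^{-r}\big)\,ds .$$
The integrand is at most $1$. By (\ref{tail}), it is at most $Ce^{1-\lambda s}$ when $r\ge1$ and $s\ge\max(1,1/\lambda)$. Dominated convergence on $(1/h,\infty)$ gives $\limsup\tau(r)/r\le1/h$. With (\ref{Z}), we conclude that $\int\s^2dm\ge h$. \qed

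\section{Proof of Proposition \ref{curvature}}

Let $t$ be a regular value of $u$. We claim that the closed surface $\Sigma_t=\{u=t\}$ is connected. Since $\M$ is contractible and noncompact, each component of $\Sigma_t$ divides $\M$ into two connected pieces, exactly one of which has compact closure. That piece contains $o$, for otherwise $u$ would be constant on it by the maximum principle. The compact pieces bounded by two distinct components would thus be nested, and $u$ would be constant on the region between them. This is impossible at a regular value, and the claim follows. If $K$ is the Gauss curvature of $\Sigma_t$, we therefore have
\begin{equation}\label{GB}
\int_{\Sigma_t}K\;\le\;4\pi .
\end{equation}

Let $\Omega=\{x\ne o:\nabla u(x)\ne0\}$. On $\Omega$, let $N=\nabla u/|\nabla u|$ and $u_{NN}=\nabla^2u(N,N)$, and let $A$ be the second fundamental form of the level surfaces. Set
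$$Q=\frac{|\nabla^2u|^2-|\nabla^2u(N,\cdot)|^2+\Ric(\nabla u,\nabla u)}{|\nabla u|}.$$
For $\e>0$, let $\phi_\e=(|\nabla u|^2+\e)^{1/2}$. Away from $o$, Bochner's formula reads
$$\D\phi_\e=\frac{|\nabla^2u|^2+\Ric(\nabla u,\nabla u)}{\phi_\e}-\frac{|\nabla^2u(\nabla u,\cdot)|^2}{\phi_\e^3}.$$
This function is at least $-C|\nabla u|$, is nonnegative at the critical points of $u$, and converges to $Q$ on $\Omega$ as $\e\to0$. Write $\eta=\chi_r(w)$. By Fatou's lemma and integration by parts,
\begin{equation}\label{bochner}
\int_\Omega\eta\,Q\;\le\;\int_{\M}|\nabla u|\,\D\eta\;=\;\int_{\M}(\chi_r''-\chi_r')(w)\,\s^3u .
\end{equation}
We have $Q\ge|\nabla u|(|A|^2-C)$ and $|K|\le|A|^2+C$. So (\ref{bochner}) shows in particular that $\eta Q$ and $\eta K|\nabla u|$ are integrable on $\Omega$.

Because $u$ is harmonic,
$$|\nabla u|^2(\operatorname{tr}A)^2=u_{NN}^2,\qquad|\nabla u|^2|A|^2=|\nabla^2u|^2-2|\nabla^2u(N,\cdot)|^2+u_{NN}^2 .$$
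Substituting these in the Gauss equation $2\Ric(N,N)=R-2K+(\operatorname{tr}A)^2-|A|^2$ gives Stern's identity \cite{St}:
\begin{equation}\label{stern}
2Q=\frac{|\nabla^2u|^2}{|\nabla u|}+(R-2K)\,|\nabla u| .
\end{equation}
Next, (\ref{defS}) can be written $uS=\nabla^2u-u\s^2\big(\frac32N\otimes N-\frac12g\big)$. As $\nabla^2u$ has trace zero,
$$u^2|S|^2=|\nabla^2u|^2-3u\s^2u_{NN}+\tfrac32u^2\s^4 .$$
The vector field $\s\nabla u=|\nabla u|\nabla u/u$ is of class $C^1$ away from $o$. Its divergence vanishes at the critical points of $u$ and equals $\s u_{NN}-u\s^3$ on $\Omega$. Dividing the last equation by $|\nabla u|=u\s$ and using (\ref{stern}), we get on $\Omega$
$$2Q=\Big(\frac{|S|^2}{\s}+\frac32\s^3+R\s\Big)u+3\dive(\s\nabla u)-2K|\nabla u| .$$

We multiply by $\eta$ and integrate. Since $\int\eta\dive(\s\nabla u)=-\int\chi_r'(w)\s^3u$, inequality (\ref{bochner}) becomes
\begin{equation}\label{key}
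\int_\Omega\Big(\frac{|S|^2}{\s}+\frac32\s^3+R\s\Big)F_r\;\le\;\int_{\M}(2\chi_r''+\chi_r')(w)\,\s^3u+2\int_\Omega\eta K|\nabla u| .
\end{equation}
The first term on the right is at most $C$, by (\ref{flux}) and the bound on $\s$. By the coarea formula and (\ref{GB}), the second is at most
$$8\pi\int_0^\infty\chi_r(\ln t)\,dt\;\le\;8\pi e^a .$$

On the left, $|S|^2/\s\ge c|S|^2$ with $c=1/\max_{Y'}\s$. On the critical set of $u$ we have $\s=0$, and $\nabla^2u=0$ almost everywhere, so that $S=0$ almost everywhere. Dividing (\ref{key}) by $Z_r$, we obtain
$$\int\Big(c|S|^2+\frac32\s^3+R\s\Big)\,dm_r\;\le\;\frac C{Z_r}.$$
The integrand is continuous on $Y'$ and $Z_r\to\infty$, so the proposition follows in the limit. \qed

\section{Proof of Proposition \ref{rigid}}

Lift $m$ to a $G$-invariant measure on $\M\times\partial\M$. Since it is harmonic, its conditional measures on the leaves $\M\times\{\xi\}$ have positive harmonic densities with respect to the volume. This is Garnett's theorem \cite{Ga}; the proof in \cite[Section 2]{L2} applies to the suspension of any compact metrizable $G$-space. Hence there is $\xi\in\partial\M$ such that $\s=2$ and $S=0$ at almost every point of $\M\times\{\xi\}$, and then at every point by continuity.

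The function $b=-\frac12\ln k_\xi$ satisfies
$$|\nabla b|=1,\qquad\nabla^2b=g-db\otimes db .$$
Its gradient flow identifies $\M$ with $\R\times b^{-1}(0)$, and the second equation integrates to $g=db^2+e^{2b}g_1$, where $g_1$ is the metric of the surface $b^{-1}(0)$. The scalar curvature of this warped product is $e^{-2b}R_{g_1}-6$. Since $R\equiv-6$, the metric $g_1$ is flat, and so $g$ has constant curvature $-1$. \qed

\section{Proof of Theorem B}

Set $P_r(x)=\sum_{\gamma\in G}F_r(\gamma x)$. This is a smooth function on $M$, and $P_r/Z_r$ is the density of the projection of $m_r$. We claim that, along our sequence,
\begin{equation}\label{uniform}
P_r/Z_r\longrightarrow1/\vol M\quad\text{uniformly on }M .
\end{equation}
Weak convergence is given by Proposition \ref{measure}, so it is enough to bound the gradients. We have $|\nabla F_r|\le Cu$ on $\{-r\le w\le a\}$, and $\nabla F_r=0$ elsewhere. Let $\rho<1$ be smaller than the injectivity radius of $M$. The balls $B(\gamma x,\rho)$ are disjoint. If the center of one of them lies in $\{-r\le w\le a\}$, then that ball avoids $B(o,1)$, and $|\nabla w|\le C$ on it. Thus $u(\gamma x)\le C\int_{B(\gamma x,\rho)}u$, and the ball is contained in $\{w\ge-r-C\}$. By (\ref{tau}) and (\ref{Z}),
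$$|\nabla P_r|\;\le\;C\,\tau(r+C)\;\le\;CZ_r .$$
This proves (\ref{uniform}).

For large $r$, define
$$\Phi_r(x)=\Big(\sqrt{F_r(\gamma^{-1}x)/P_r(x)}\Big)_{\gamma\in G}.$$
It is an equivariant map to the unit sphere of $\ell^2(G)$. It is smooth because $\sqrt{\chi_r}$ is smooth. The radial projection to the unit sphere has a differential of operator norm $P_r^{-1/2}$ at a vector of norm $P_r^{1/2}$. Hence
$$|d\Phi_r|^2(x)\;\le\;\frac14\sum_\gamma\frac{F_r(\gamma x)}{P_r(x)}\,|\nabla\ln F_r|^2(\gamma x),$$
the sum being over those $\gamma$ for which $F_r(\gamma x)>0$. The weights $F_r(\gamma x)/P_r(x)$ add up to one. By Jensen's inequality and (\ref{uniform}),
$$\int_M|d\Phi_r|^3\;\le\;(1+o(1))\,\frac{\vol M}{8Z_r}\int_{\{F_r>0\}}\frac{|\chi_r+\chi_r'|^3}{\chi_r^2}(w)\,\s^3u .$$
Because of the fourth powers in the definition of $\chi_r$, the quotient $|\chi_r+\chi_r'|^3/\chi_r^2$ is uniformly bounded. It equals $\chi_r$ outside two intervals of length one. By (\ref{flux}), the last integral is therefore $Z_r\int\s^3dm_r+O(1)$. Letting $r\to\infty$ and using (\ref{cubic}), we find
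$$E(g)\;\le\;\frac{\vol M}8\int\s^3\,dm\;\le\;\frac18\Big(\frac23\Big)^{3/2}\int_MR_-^{3/2}\;=\;\int_M\Big(\frac{R_-}6\Big)^{3/2},$$
as claimed. \qed

\section{Proof of Theorem C}

Choose an embedded wedge of circles in $M$ which generates $G$, and let $L$ be the boundary of a regular neighborhood of it. Then $L$ is a connected sum of copies of $S^1\times S^{n-2}$, and $\pi_1(L)\to G$ is onto. Since $n\ge4$, $L$ has a metric $g_L$ of positive scalar curvature (\cite{GL1}, \cite{SY}). Take a metric on $M$ which equals $dt^2+g_L$ near $L$, and rescale it, together with $g_L$, so that $R\ge-1$. The preimage $\widehat L$ of $L$ in $\M$ is a connected regular cover of $L$ with the nonamenable group $G$. The bottom $\lambda_L$ of its spectrum is therefore positive (\cite{Br}).

Fix $\delta\in(0,1)$. Cut $M$ along $L$ and insert a cylinder with the metric $dt^2+f(t)^2g_L$, where $\delta\le f\le1$, $f=1$ near both ends, and $f=\delta$ on an interval $I$. The resulting manifold is diffeomorphic to $M$. On the cylinder,
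$$R=f^{-2}\big(R_{g_L}-2(n-1)ff''-(n-1)(n-2)f'^2\big).$$
By making the two transitions long, we can keep $|f'|$ and $|f''|$ below a small constant independent of $\delta$, so that this expression is positive. The new metric thus has $R\ge-1$. It also has $\Ric\ge-C\delta^{-2}$, and hence $v\le C\delta^{-1}$ by Bishop's inequality, with $C$ independent of $\delta$ and $I$. We take $I$ so long that $I\times L$ carries at least half of the volume.

Let $H(t)=-\int p_t(o,y)\ln p_t(o,y)\,dy$. Then $h=\lim H(t)/t$ (\cite{K}), and the heat equation gives
$$H'(t)=4\int_{\M}\big|\nabla\sqrt{p_t(o,\cdot)}\big|^2 .$$
We keep only the part of this integral over $I\times\widehat L$, and only the derivatives along the slices $\{s\}\times\widehat L$. Each slice has bottom of spectrum $\lambda_L\delta^{-2}$. Therefore
$$H'(t)\;\ge\;4\lambda_L\,\delta^{-2}\;\mathbb P\big(X_t\in I\times\widehat L\big).$$
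The law of the projection of $X_t$ to $M$ converges to the normalized volume, so the probability has a limit which is at least $1/2$. Using (\ref{chain}), we conclude that
$$h\;\ge\;2\lambda_L\,\delta^{-2},\qquad\ell\;\ge\;h/v\;\ge\;2\lambda_L\,C^{-1}\delta^{-1}.$$
Both lower bounds tend to infinity as $\delta\to0$. \qed

\end{document}
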